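\documentclass[12pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{question}{Question}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ah}{\widehat{A}}

\begin{document}
\title{Diagonal Orbits, Division Algebras of Degree Four and Non-Homogeneous Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D$ be a central division algebra of degree four over $\Q$ which is ramified
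only at $2$ and $3$, let $\Gamma<\SL_4(\R)$ be an associated cocompact lattice,
and let $A$ be the group of all positive diagonal matrices in $\SL_4(\R)$.
We prove that $\Gamma\backslash\SL_4(\R)$ contains uncountably many $A$-minimal
sets which have Hausdorff dimension $3=\dim A$ and are not orbits.
The same holds for infinitely many other division algebras.
Each of these sets carries an ergodic $A$-invariant probability measure which is
not homogeneous. This disproves the measure classification conjecture for the
full diagonal group on quotients defined by division algebras, in the form stated
by Einsiedler, Lindenstrauss, Michel and Venkatesh.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

\noindent In their paper \textsl{Distribution of periodic torus orbits on homogeneous
spaces} \cite{ELMV}, M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh
studied the action of the full diagonal group on $\Gamma\backslash\PGL_n(\R)$,
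$n\geq 3$. Their compact examples are those in which $\Gamma$ comes from an order
in a division algebra of degree $n$ over $\Q$. General conjectures of Furstenberg,
of Katok and Spatzier \cite{KS} and of Margulis \cite{Mar} predict that these
actions are very rigid, and lead to two questions about such a compact quotient:
\begin{enumerate}
\item Is every ergodic invariant probability measure homogeneous?
\item Is every orbit closure homogeneous? Is at least every minimal set a single orbit?
\end{enumerate}
A positive answer to the first question is conjectured in
\cite[Conjecture 1.2, case (L-2)]{ELMV}. The evidence includes the classification
of measures of positive entropy in \cite{EKL} and \cite{EL}, and the description
in \cite{LW} of orbit closures which contain a compact orbit.

Non-homogeneous behaviour has been found in several neighbouring situations.
The example of Rees (see \cite{LW}) uses a cocompact lattice in $\SL_3(\R)$ of a
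different type, and comes from a geodesic flow on a surface.
Maucourant \cite{Mau} treats proper subgroups of the diagonal group.
The orbits of Shapira \cite{Sh}, Lindenstrauss and Shapira \cite{LS} and
Tomanov \cite{T} are unbounded.
Very recently Wang and Wei \cite{WW} found bounded orbits with non-homogeneous
closure for the Cartan subgroup on $\mathrm{Sp}_{2m}(\R)/\mathrm{Sp}_{2m}(\Z)$,
and for diagonal subgroups of rank between $2$ and $n-2$ on $\SL_n(\R)/\SL_n(\Z)$.
In positive characteristic there are the examples of \cite{ANL}, \cite{LaS} and
\cite{HS}. None of these works answers either of the two questions.

Our main results, theorem \ref{main} and corollary \ref{measures}, answer both in
the negative, for $n=4$ and infinitely many division algebras. They say nothing
about other values of $n$.

The heart of the matter is lemma \ref{hard}. It attaches a diagonal orbit to every
integer valued function on $\Z^2$ which changes by at most one along each edge and
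is harmonic modulo $3$. Aperiodic functions of this kind are then supplied by a
substitution. The identity behind the lemma is a quaternionic form of the zero
curvature representation of Hirota's equation, see \cite{BP} and \cite{BMS}, in the
case which describes Schramm's circle patterns \cite{Sc}. Substitutive structures
appear in positive characteristic in \cite{ANL}, \cite{LaS} and \cite{CV}.
An earlier instance in characteristic zero of an automatic sequence whose Hankel
determinants obey a finite rule is due to Bacher \cite{Ba}.
No result of these papers is needed for the proofs.\\

\noindent In section 5 we show that, unlike the example of Rees, our sets do not
come from a geodesic flow: the only one-parameter algebraic factors available are
rotations of a circle.\\

\noindent The last section concerns limits of compact orbits. We give explicit
sequences of compact orbits whose limit measures have no homogeneous ergodic
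component.

\section{Definitions, notation and statement of the main theorem}

\subsection{Division algebras}

\noindent We use the following classical facts, see \cite[\S\S 31--32]{Re}.
The Brauer class of a central simple algebra over a number field is determined by
its local invariants in $\Q/\Z$. Almost all of them vanish and their sum is zero,
and every such family which vanishes at the infinite places occurs. The order of
a local invariant is the local index, and the degree of the division algebra in
the class is the least common multiple of the local indices. An extension of
scalars multiplies each invariant by the local degree.

\begin{defn}
A central division algebra $D$ of degree $4$ over $\Q$ is \textbf{suitable} if
\begin{itemize}
\item[(i)] $D\otimes\R\cong M_4(\R)$,
\item[(ii)] the local index of $D$ is $4$ at the primes $2$ and $3$,
\item[(iii)] every other prime at which $D$ is ramified is congruent to $\pm3$
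modulo $8$, and the local index there is $2$.
\end{itemize}
\end{defn}

\noindent The simplest example has invariant $\frac14$ at $2$, invariant $-\frac14$
at $3$, and no other ramification. Adding the invariant $\frac12$ at an even number
of further primes congruent to $\pm 3$ modulo $8$ gives infinitely many more.\\

\noindent Put $G=\SL_4(\R)$ and fix an isomorphism $D\otimes\R\cong M_4(\R)$.
If $\OO$ is an order of $D$, the group $\OO^1$ of its elements of reduced norm one
is a cocompact lattice in $G$. A subgroup of $G$ commensurable with $\OO^1$ is
called a lattice \textbf{associated with} $D$. This notion does not depend on $\OO$.

\subsection{Homogeneous sets and measures}

\noindent Let $\Ah$ be the group of diagonal matrices in $G$ and let $A\cong\R^3$ be
its subgroup, of finite index, of matrices with positive entries. Both act on
$\Gamma\backslash G$ from the right.

A \textbf{minimal set} is a nonempty closed $A$-invariant set with no proper subset
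of the same kind. Distinct minimal sets are disjoint. A closed set is
\textbf{homogeneous} if it is an orbit of a closed subgroup of $G$. A probability
measure is \textbf{homogeneous} if it is invariant under a closed subgroup of $G$
and gives full mass to one orbit of that subgroup.

\subsection{Main theorem}

\begin{theorem}
\label{main}
Let $D$ be suitable and let $\Gamma<G$ be a lattice associated with $D$. Then
$\Gamma\backslash G$ contains uncountably many minimal sets $M$ such that
\begin{itemize}
\item[(i)] $M$ contains no compact $A$-orbit,
\item[(ii)] $M$ has Hausdorff dimension $3$.
\end{itemize}
None of these sets is homogeneous.
\end{theorem}

\section{Notation for the proof}

\noindent Let $e_1=(1,0)$, $e_2=(0,1)$, and set
\[
f_1=e_1+e_2,\qquad f_2=e_1-e_2,\qquad \Lambda=\Z f_1\oplus\Z f_2 .
\]
For $u,v\in\Z^2$ we write $u\sim v$ if $u-v\in\{\pm e_1,\pm e_2\}$.
A \textbf{quadrant} is a translate of $\Z_{\geq0}^2$.\\

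\noindent A function $h:\Z^2\to\Z$ is \textbf{admissible} if
\begin{equation}
\label{lip}
|h(u)-h(v)|\leq 1\quad\text{whenever } u\sim v,
\end{equation}
\begin{equation}
\label{harm}
\sum_{u\sim v}h(u)\equiv h(v)\pmod 3\quad\text{for every } v.
\end{equation}
Let $\HH$ be the set of admissible functions modulo additive constants. Accordingly,
two functions are said to \textbf{agree} on a set if their difference is constant
there. Recording the increments along edges identifies $\HH$ with a closed subset
of a product of copies of $\{-1,0,1\}$, so $\HH$ is compact. The group $\Z^2$ acts
on $\HH$ by $(\sigma^vh)(u)=h(u+v)$. We often write $h_{i,j}$ for $h(i,j)$.

\begin{remark}
For $d\in\{-1,0,1\}$ one has $\tan(\frac\pi4+\frac{d\pi}3)=(-2-\sqrt3)^d$. Thus for
admissible $h$ the function $r=(-2-\sqrt3)^h$ satisfies
$\sum_{u\sim v}\arctan(r(u)/r(v))\equiv0$ modulo $\pi$. This is a signed version of
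the equation for the radii of a circle pattern in \cite{Sc}. We shall not use this.
\end{remark}

\section{Proof of the theorem}

\noindent We first state lemma \ref{hard}, which contains all the arithmetic, and
deduce the theorem from it by combinatorial arguments. The lemma is proved in the
second subsection.

\subsection{Deduction of theorem \ref{main} from lemma \ref{hard}}

\subsubsection{The main lemma}

\begin{lemma}
\label{hard}
Let $D$ be suitable. There are an isomorphism $D\otimes\R\cong M_4(\R)$, an order
$\OO\subset D$, a map $\Phi:\HH\to G$, a compact set $Q\subset\Ah$ containing the
identity, and a constant $c$, such that the following hold with $\Gamma=\OO^1$.
\begin{itemize}
\item[(a)] If $h$ and $h'$ agree on $[-n,n]^2$, then
$\|\Phi(h)-\Phi(h')\|\leq c\,2^{-n}$.
\item[(b)] For every $h\in\HH$,
\[
\Gamma\Phi(h)\Ah=\bigcup_{v\in\Lambda}\Gamma\Phi(\sigma^vh)Q .
\]
\item[(c)] If $\Phi(h')\in\Phi(h)\Ah$, then $h$ and $h'$ agree on $\Z_{\geq0}^2$.
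\end{itemize}
\end{lemma}

\noindent It is enough to prove the theorem for this isomorphism and this lattice.
Indeed, another isomorphism replaces $\Gamma$ by $g\Gamma g^{-1}$ with
$g\in\GL_4(\R)$. If $d$ is diagonal and $\det d=\det g$, then $x\mapsto gxd^{-1}$
induces an $A$-equivariant diffeomorphism between the two quotients.
Commensurable lattices give quotients with a common finite cover. Under a finite
equivariant covering the image of a minimal set is minimal, each minimal set
downstairs is the image of at least one and of only finitely many minimal sets, and
(i) and (ii) hold for a minimal set if and only if they hold for its image.

\subsubsection{Two substitutions}

\noindent For $\gamma=\pm1$ and integers $p,q$ with $|p-q|\leq1$, put
\[
m_\gamma(p,q)=
\begin{cases}
p+\gamma & \text{if } p=q,\\
\min(p,q) & \text{if } p\neq q \text{ and } \gamma=1,\\
\max(p,q) & \text{if } p\neq q \text{ and } \gamma=-1.
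\end{cases}
\]
This integer differs by at most one from each of $p$ and $q$, and in all cases
\begin{equation}
\label{mcong}
m_\gamma(p,q)\equiv\gamma-p-q\pmod 3 .
\end{equation}
For admissible $h$ define $H=S_\gamma h$ by
\begin{equation}
\label{subst}
\begin{aligned}
H_{3i,3j}=H_{3i\pm1,3j\pm1}&=h_{i,j}\qquad\text{(all four choices of signs)},\\
H_{3i+1,3j}=H_{3i+2,3j}&=m_\gamma(h_{i,j},h_{i+1,j}),\\
H_{3i,3j+1}=H_{3i,3j+2}&=m_{-\gamma}(h_{i,j},h_{i,j+1}).
\end{aligned}
\end{equation}
This commutes with adding constants, and $S_\gamma\sigma^v=\sigma^{3v}S_\gamma$.

\begin{lemma}
\label{closed}
$S_\gamma$ maps $\HH$ continuously into $\HH$.
\end{lemma}

\begin{proof}
Continuity is clear. At two neighbouring points the values of $H$ are equal, or are
the values of $h$ at neighbouring points, or are of the form $p$ and
$m_{\pm\gamma}(p,q)$. This gives (\ref{lip}).

For (\ref{harm}) put $p=h_{i,j}$, $q=h_{i+1,j}$, $r=h_{i,j+1}$ and use
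(\ref{mcong}). At $(3i,3j)$ the sum of $H$ over the four neighbours is congruent to
\[
2\gamma-2\gamma-4p-\sum_{u\sim(i,j)}h(u)\equiv-5p\equiv p .
\]
At $(3i+1,3j)$ it equals $3p+m_\gamma(p,q)\equiv m_\gamma(p,q)$.
At $(3i+1,3j+1)$ it equals
\[
m_\gamma(p,q)+m_{-\gamma}(p,r)+q+r\equiv-2p\equiv p .
\]
In each case we obtain the value of $H$ at the point. The remaining points are
treated by reflecting in a coordinate axis, or by exchanging the axes and changing
the sign of $\gamma$.
\end{proof}

\noindent For a sequence $\boldsymbol\gamma=(\gamma_1,\gamma_2,\dots)$ of signs let
\[
\Omega_{\boldsymbol\gamma,n}
=\{\sigma^uS_{\gamma_1}\cdots S_{\gamma_n}g:\ u\in\Z^2,\ g\in\HH\},
\qquad
\Omega_{\boldsymbol\gamma}=\bigcap_{n\geq1}\Omega_{\boldsymbol\gamma,n}.
\]
Here $u$ may be restricted to $[0,3^n)^2$. The sets $\Omega_{\boldsymbol\gamma,n}$
are therefore compact. They are shift invariant and decreasing, and are nonempty
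because $0\in\HH$. So $\Omega_{\boldsymbol\gamma}$ is nonempty, compact and shift
invariant.

\subsubsection{Two combinatorial lemmas}

\begin{lemma}
\label{recog}
Suppose that $h\in\Omega_{\boldsymbol\gamma}$ and $h'\in\Omega_{\boldsymbol\gamma'}$
agree on a quadrant. Then $\boldsymbol\gamma=\boldsymbol\gamma'$. If moreover
$h'=\sigma^vh$, then $v=0$.
\end{lemma}

\begin{proof}
Call $u$ a \emph{centre} of a function $H$ if $H$ takes the value $H(u)$ at all four
points $u+(\pm1,\pm1)$. Let $g$ be a shift of an element of $S_1\HH\cup S_{-1}\HH$,
and let $H=S_\gamma g$. Every point of $3\Z^2$ is a centre of $H$. We claim that each
of the other eight cosets of $3\Z^2$ has, in every quadrant, a point which is not a
centre.

By (\ref{subst}), every quadrant contains a point $(i,j)$ with
$g_{i,j}=g_{i+1,j}$. Call this value $p$. Then $H$ equals $p+\gamma$ at $(3i+1,3j)$
and $(3i+2,3j)$, and equals $p$ at $(3i+1,3j\pm1)$ and $(3i+2,3j\pm1)$. None of these
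six points is a centre. This deals with six cosets, and a point with
$g_{i,j}=g_{i,j+1}$ deals with the other two in the same way.

Now let $g'$ be another function like $g$, and suppose that $\sigma^uS_\gamma g$ and
$\sigma^{u'}S_{\gamma'}g'$ agree on a quadrant. By the claim, $u'=u+3w$ for some
$w\in\Z^2$. Hence $S_\gamma g$ and $S_{\gamma'}\sigma^wg'$ agree on a quadrant.
Restricting to $3\Z^2$, we see that $g$ and $\sigma^wg'$ agree on a quadrant, and
then $\gamma=\gamma'$ by (\ref{mcong}).

Given $n$, write $h=\sigma^uS_{\gamma_1}\cdots S_{\gamma_{n+1}}g_0$ and
$h'=\sigma^{u'}S_{\gamma'_1}\cdots S_{\gamma'_{n+1}}g_0'$. Applying the last
paragraph $n$ times gives $\gamma_i=\gamma_i'$ for $i\leq n$ and $u\equiv u'$ modulo
$3^n$. If $h'=\sigma^vh$ we may take $g_0'=g_0$ and $u'=u+v$, so that
$v\in3^n\Z^2$. As $n$ is arbitrary, both assertions follow.
\end{proof}

\begin{lemma}
\label{count}
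Modulo constants, the elements of $\Omega_{\boldsymbol\gamma}$ have at most
$3^{24}\cdot9^n$ different restrictions to $[-3^n,3^n]^2$.
\end{lemma}

\begin{proof}
For a positive integer $r$, the restriction of $S_\gamma g$ to $[-3r,3r]^2$ is
determined by that of $g$ to $[-r,r]^2$. So for $u\in[0,3^n)^2$ the restriction of
$\sigma^uS_{\gamma_1}\cdots S_{\gamma_n}g$ to $[-3^n,3^n]^2$ is determined by $u$ and
by the restriction of $g$ to the $25$ points of $[-2,2]^2$.
\end{proof}

\subsubsection{Proof of theorem \ref{main}}

\begin{proof}
Let $\Gamma$, $\Phi$ and $Q$ be as in lemma \ref{hard}, and let
$\pi:G\to\Gamma\backslash G$ be the projection. For a compact shift invariant set
$\Omega\subset\HH$ put $Y(\Omega)=\pi(\Phi(\Omega)\Ah)$. By (b),
\begin{equation}
\label{Y}
Y(\Omega)=\pi(\Phi(\Omega)Q).
\end{equation}
As $\Phi$ is continuous by (a), this set is compact and $A$-invariant. Write
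$Y_{\boldsymbol\gamma}=Y(\Omega_{\boldsymbol\gamma})$ and choose a minimal set
$M_{\boldsymbol\gamma}\subset Y_{\boldsymbol\gamma}$.\\

\noindent 1. \underline{$Y_{\boldsymbol\gamma}$ contains no compact orbit}.

\noindent Otherwise $\pi(\Phi(h)\Ah)$ is compact for some
$h\in\Omega_{\boldsymbol\gamma}$. The stabilizer of $\pi(\Phi(h))$ is then cocompact
in $\Ah$, so $\Gamma\Phi(h)\Ah=\Gamma\Phi(h)Q'$ with $Q'\subset\Ah$ compact. By (b),
for each $v\in\Lambda$ we have
\[
\Phi(\sigma^vh)=g_v\Phi(h)q_v,\qquad g_v\in\Gamma,\quad q_v\in Q'.
\]
The elements $g_v$ lie in a compact set, hence in a finite set. So there are
$v\neq v'$ with $\Phi(\sigma^vh)\in\Phi(\sigma^{v'}h)\Ah$. By (c), $\sigma^vh$ and
$\sigma^{v'}h$ agree on a quadrant, contrary to lemma \ref{recog}.\\

\noindent 2. \underline{The dimension}.

\noindent By (a) and lemma \ref{count}, $\Phi(\Omega_{\boldsymbol\gamma})$ is covered
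by $3^{24}\cdot9^n$ sets of diameter at most $c\,2^{-3^n}$. Its upper box dimension
is therefore zero. By (\ref{Y}), $Y_{\boldsymbol\gamma}$ is a Lipschitz image of
$\Phi(\Omega_{\boldsymbol\gamma})\times Q$, and so has Hausdorff dimension at most
$3$. Every $A$-orbit has dimension $3$, hence
$\dim M_{\boldsymbol\gamma}=\dim Y_{\boldsymbol\gamma}=3$.\\

\noindent 3. \underline{There are uncountably many sets $M_{\boldsymbol\gamma}$}.

\noindent If $\pi(g)\in Y_{\boldsymbol\gamma}$, then
$\Phi(\Omega_{\boldsymbol\gamma})$ meets one of the countably many cosets $g'g\Ah$,
$g'\in\Gamma$. By (c) and lemma \ref{recog}, a given coset meets
$\Phi(\Omega_{\boldsymbol\gamma})$ for at most one $\boldsymbol\gamma$. So a point
lies in $Y_{\boldsymbol\gamma}$ for only countably many $\boldsymbol\gamma$, and the
map $\boldsymbol\gamma\mapsto M_{\boldsymbol\gamma}$ has countable fibres.\\

\noindent 4. \underline{Non-homogeneity}.

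\noindent Let $M$ be a minimal set satisfying (i) and (ii), and suppose that it is
homogeneous. Then the closed group $F=\{g\in G:Mg=M\}$ contains $A$ and acts
transitively on $M$, with discrete stabilizers. By (ii) it has dimension $3$, so $A$
is open in $F$. The $A$-orbits in $M$ are then open, hence closed, hence compact.
This contradicts (i).
\end{proof}

\subsection{Proof of lemma \ref{hard}}

\subsubsection{Preliminaries}

\noindent Let $K=\Q(\sqrt2)$ and $\varepsilon=1+\sqrt2$. Let $\omega$ be a primitive
cube root of unity, and let $z\mapsto\bar z$ be the nontrivial automorphism of
$K(\omega)$ over $K$. Consider the quaternion algebra over $K$ given by
\begin{equation}
\label{B}
B=K(\omega)\oplus K(\omega)J,\qquad Jz=\bar zJ,\qquad J^2=1+t^2,
\end{equation}
with $t=\varepsilon$. The element $(t^2+\omega)J$ has square
$(t^4-t^2+1)(1+t^2)=1+t^6$. Hence, for every $j\geq0$, the same algebra $B$ has the
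presentation (\ref{B}) with
\[
t=\varepsilon^{3^j}.
\]
We shall use this presentation with $j$ large. Note that $t$ is a unit whose Galois
conjugate is $-1/t$.

\begin{pro}
\label{embed}
$B$ is ramified exactly at the primes $(\sqrt2)$ and $(3)$ of $K$, and is isomorphic
to a $\Q$-subalgebra of every suitable $D$.
\end{pro}

\begin{proof}
The number $1+\varepsilon^2=2\sqrt2\,\varepsilon$ is totally positive and is a unit
away from $(\sqrt2)$, while $K(\omega)/K$ is unramified at the finite primes other
than the inert prime $(3)$. So $B$ splits away from these two primes. The residue
field at $(\sqrt2)$ is $\mathbb{F}_2$, so there $\omega$ generates the unramified
quadratic extension. As $1+\varepsilon^2$ has odd valuation it is not a local norm,
and $B$ ramifies at $(\sqrt2)$. The invariants sum to zero, so $B$ also ramifies
at $(3)$.

All primes at which $D$ ramifies have local degree $2$ in $K$. Therefore
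$D\otimes K$ has the same invariants as $B$, and $D\otimes K\cong M_2(B)$. Thus $B^2$
is a left $D$-module with a commuting right action of $B$. It has dimension $16$ over
$\Q$, so it is free of rank one over $D$. Its $D$-endomorphisms are then the right
multiplications by elements of $D$, and we obtain an embedding $B\to D$.
\end{proof}

\noindent The two real places of $K$ send $t$ to $t_1=t$ and to $t_2=-1/t$. For
$k=1,2$ define an action $\iota_k$ of $B$ on the real plane $\C$ as follows.
The field $K$ acts by real scalars through the $k$th place, $\omega$ acts as
multiplication by $e^{2\pi i/3}$, which we also denote by $\omega$, and
\[
\iota_k(J)\zeta=\sqrt{1+t_k^2}\;\bar\zeta .
\]
Then $\det\iota_k(b)$ is the image of the reduced norm $\Nrd(b)\in K$ at the $k$th
place. Up to isomorphism, $\iota_1\oplus\iota_2$ is the only faithful
four-dimensional module of $B\otimes_\Q\R\cong M_2(\R)\times M_2(\R)$. So we may
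choose the isomorphism $D\otimes\R\cong M_4(\R)$ in such a way that
\[
b=\diag(\iota_1(b),\iota_2(b))\qquad\text{for all } b\in B.
\]
Let $\OO_B$ be a maximal order of $B$ containing $\sqrt2$, $\omega$ and $J$. Let
$\OO$ be an order of $D$ containing $\OO_B$, and put $\Gamma=\OO^1$.

\subsubsection{A cocycle}

\noindent For $z\in K(\omega)$ put
\[
L(z)=t+z+J\in B .
\]
If $z\bar z=1$, then
\begin{equation}
\label{norm}
\Nrd\,L(z)=(t+z)(t+\bar z)-(1+t^2)=t(z+\bar z).
\end{equation}

\begin{pro}
\label{identity}
Let $\alpha^3=1$, and let $z_1,z_2$ be sixth roots of unity with
$\alpha z_1z_2=-\bar\alpha$. Then
\[
L(z_2)\,\alpha\,L(z_1)
=t(\alpha+\bar\alpha)\,L\!\left(\frac{\alpha(z_1+z_2)}{\alpha+\bar\alpha}\right).
\]
\end{pro}

\begin{proof}
By (\ref{B}) the left side equals
\[
\alpha(t+z_1)(t+z_2)+\bar\alpha(1+t^2)
+\big(\alpha(t+z_2)+\bar\alpha(t+\bar z_1)\big)J .
\]
The terms not involving $t$ are $\alpha z_1z_2+\bar\alpha$ and
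$\bar z_1(\alpha z_1z_2+\bar\alpha)J$, and both vanish. What remains is
$t\big((\alpha+\bar\alpha)(t+J)+\alpha(z_1+z_2)\big)$.
\end{proof}

\noindent For $h\in\HH$ define
\begin{equation}
\label{P}
\begin{aligned}
P_1(h)&=\omega^{\,h_{0,0}+h_{1,0}+h_{1,1}}\;L\big(\omega^{\,h_{0,0}-h_{1,0}}\big),\\
P_2(h)&=\omega^{-(h_{0,0}+h_{0,1}+h_{1,1})}\;L\big(-\omega^{\,h_{0,1}-h_{0,0}}\big).
\end{aligned}
\end{equation}
These elements are invertible by (\ref{norm}), and do not change when a constant is
added to $h$.

\begin{pro}
\label{flat}
For every $h\in\HH$,
\[
P_2(\sigma^{e_1}h)P_1(h)\in\Q^\times\cdot P_1(\sigma^{e_2}h)P_2(h).
\]
\end{pro}

\begin{proof}
Let $s=h_{1,1}-h_{0,0}$. If $d,d'\in\{-1,0,1\}$ and $d+d'=s$, then the number
\[
y=\frac{\omega^s-\omega^{-s}}{\omega^{d-d'}+\omega^{d'-d}}
\]
depends only on $s$. Indeed, the numerator vanishes if $s=0$, and the denominator is
$-1$ if $|s|=1$ and is $2$ if $|s|=2$. Put $\alpha=\omega^{d'-d}$. Then
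\[
\alpha\cdot\omega^{-d}\cdot(-\omega^{d'})=-\alpha^2=-\bar\alpha,
\qquad
\alpha(\omega^{-d}-\omega^{d'})=\omega^s-\omega^{-s}.
\]
By proposition \ref{identity}, both $L(-\omega^{d'})\,\alpha\,L(\omega^{-d})$ and
$L(\omega^{-d})\,\alpha\,L(-\omega^{d'})$ belong to $\Q^\times tL(y)$.

First take $d=h_{1,0}-h_{0,0}$ and $d'=h_{1,1}-h_{1,0}$. Then $\alpha$ is the power
of $\omega$ standing in front of $L$ in $P_1(h)$, and so
\[
P_2(\sigma^{e_1}h)P_1(h)\in\Q^\times\,t\,\omega^{-(h_{1,0}+h_{1,1}+h_{2,1})}L(y).
\]
Next take $d'=h_{0,1}-h_{0,0}$ and $d=h_{1,1}-h_{0,1}$. Then $\alpha$ is the power of
$\omega$ standing in front of $L$ in $P_2(h)$, and so
\[
P_1(\sigma^{e_2}h)P_2(h)\in\Q^\times\,t\,\omega^{\,h_{0,1}+h_{1,1}+h_{1,2}}L(y).
\]
The two displayed powers of $\omega$ are equal, by (\ref{harm}) at the point $(1,1)$.
\end{proof}

\noindent By (\ref{norm}), $\Nrd\,P_i(h)$ is $\pm t$ or $\pm2t$. Let
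$\widetilde P_i(h)$ be $P_i(h)$ in the first case and $P_i(h)/\sqrt2$ in the second.
Then $\widetilde P_i(h)$ has reduced norm $\pm t$, which is a unit. It lies in the
completion of $\OO_B$ at every prime other than $(\sqrt2)$. It also does so at
$(\sqrt2)$, because there $B$ is a division algebra, whose maximal order consists of
all elements of integral reduced norm. Therefore $\widetilde P_i(h)\in\OO_B^\times$.

For the normalized elements, proposition \ref{flat} holds with a scalar
$\kappa\in K^\times$. Taking reduced norms gives $\kappa^2=\pm1$, so $\kappa=\pm1$.
Multiplying along lattice paths, we obtain a unique map
$C:\Z^2\times\HH\to\OO_B^\times/\{\pm1\}$ with
\begin{equation}
\label{cocycle}
C(e_i,h)=\widetilde P_i(h),\qquad C(u+v,h)=C(u,\sigma^vh)\,C(v,h).
\end{equation}
The sign ambiguity will be harmless, since $-1\in\Gamma\cap\Ah$. As a $4\times4$
matrix, $\widetilde P_i(h)$ has determinant $t_1t_2=-1$. It follows that
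\begin{equation}
\label{inGamma}
C(v,h)\in\Gamma\qquad\text{for all } v\in\Lambda .
\end{equation}

\subsubsection{Invariant lines}

\noindent We represent a real line $\R\zeta\subset\C$ by the point $\zeta/\bar\zeta$
of the unit circle, and measure distances by arc length. For a sixth root of unity
$\xi$, let $U(\xi)$ be the closed arc of length $\frac15$ centred at $\xi$. These six
arcs are pairwise disjoint. For $h\in\HH$ put
\[
\begin{aligned}
u_1(h)&=\omega^{\,h_{0,0}+h_{1,0}+h_{0,-1}}, &\qquad s_1(h)&=-1,\\
u_2(h)&=\omega^{\,h_{0,0}-h_{0,1}}, &\qquad s_2(h)&=-\omega^{\,h_{1,0}-h_{0,0}} .
\end{aligned}
\]
Since $u_k(h)^3=1$ and $s_k(h)^3=-1$, we always have $u_k(h)\neq s_k(h)$.
By (\ref{harm}) we also have $u_1(h)=\omega^{-(h_{0,0}+h_{-1,0}+h_{0,1})}$.

Let $a,z$ be sixth roots of unity. As $t\to\infty$,
\[
t^{-1}\iota_1(aL(z))\longrightarrow\big(\zeta\mapsto a(\zeta+\bar\zeta)\big),
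\qquad
\iota_2(aL(z))\longrightarrow\big(\zeta\mapsto a(z\zeta+\bar\zeta)\big).
\]
Both limits have rank one. The first has kernel $-1$ and image $a^2$, and the second
has kernel $-\bar z$ and image $a^2z$. Substituting (\ref{P}) gives the following
table.
\begin{equation}
\label{table}
\begin{array}{c|c|c}
\text{limit of} & \text{kernel} & \text{image}\\ \hline
t^{-1}\iota_1P_1(h) & s_1(h) & u_1(\sigma^{e_1}h)\\
t^{-1}\iota_1P_2(h) & s_1(h) & u_1(\sigma^{e_2}h)\\
\iota_2P_1(h) & s_2(h) & u_2(\sigma^{e_1}h)\\
\iota_2P_2(h) & u_2(h) & s_2(\sigma^{e_2}h)
\end{array}
\end{equation}

\begin{pro}
\label{lines}
If $t$ is large enough, then for $k=1,2$ and $h\in\HH$ there are lines
$\ell_k^+(h)\in U(u_k(h))$ and $\ell_k^-(h)\in U(s_k(h))$ such that:
\begin{enumerate}
\item $\iota_kC(v,h)$ maps $\ell_k^\pm(h)$ to $\ell_k^\pm(\sigma^vh)$, for all
$v\in\Z^2$.
\item If $h$ and $h'$ agree on $[-n-1,n+1]^2$, then $\ell_k^\pm(h)$ and
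$\ell_k^\pm(h')$ are at distance at most $2^{-n}$.
\item If $\ell_k^\pm(h)=\ell_k^\pm(h')$ for both signs and both $k$, then $h$ and
$h'$ agree on $\Z_{\geq0}^2$.
\item Let $\chi_k(v,h)=\log(\lambda^+/\lambda^-)$, where $\lambda^\pm$ is the factor
by which $\iota_kC(v,h)$ multiplies lengths on $\ell_k^\pm(h)$, and let
$\chi=(\chi_1,\chi_2)$. Then, with absolute implied constants,
\[
\chi(f_1,h)=(2\log t,0)+O(1),\qquad \chi(f_2,h)=(0,2\log t)+O(1).
\]
\end{enumerate}
\end{pro}

\begin{proof}
Let $V_1=\{e_1,e_2\}$ and $V_2=\{e_1,-e_2\}$. The inverse of a $2\times2$ matrix is
proportional to its adjugate, and taking the adjugate of a matrix of rank one
exchanges kernel and image. So (\ref{table}) shows that for $w\in V_k$ a scalar
multiple of $\iota_kC(w,h)$ tends, as $t\to\infty$, to a map of rank one with kernel
$s_k(h)$ and image $u_k(\sigma^wh)$. Away from the kernel, the induced maps on lines
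tend in $C^1$ to a constant map. Only finitely many matrices $aL(z)$ are involved.
Hence for large $t$, all $h$ and all $w\in V_k$, we have maps
\[
\begin{aligned}
\iota_kC(w,h)&:\ U(u_k(h))\to U(u_k(\sigma^wh)),\\
\iota_kC(w,h)^{-1}&:\ U(s_k(\sigma^wh))\to U(s_k(h)),
\end{aligned}
\]
and both are $\frac12$-Lipschitz.

1. Consider the space of all functions $\ell$ on $\HH$ with $\ell(h)\in U(u_k(h))$.
It is complete in the supremum metric. For $w\in V_k$ the formula
\[
(T_w\ell)(\sigma^wh)=\iota_kC(w,h)\,\ell(h)
\]
defines a contraction of this space. The two contractions commute by
(\ref{cocycle}), so they have the same fixed point, which we call $\ell_k^+$.
The inverse maps give $\ell_k^-$ in the same way. As $V_k$ generates $\Z^2$,
assertion 1 follows.

2. The line $\ell_k^+(h)$ lies in the image of $U(u_k(\sigma^{-ne_1}h))$ under
$\iota_kC(ne_1,\sigma^{-ne_1}h)$. This image is an arc of length at most $2^{-n}$,
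and it is determined by the restriction of $h$ to $[-n-1,n+1]^2$. For $\ell_k^-(h)$
use the image of $U(s_k(\sigma^{ne_1}h))$ under $\iota_kC(ne_1,h)^{-1}$.

3. The line $\ell_2^-(h)$ determines $s_2(h)$, and hence, by (\ref{lip}), the
increment $h_{1,0}-h_{0,0}$. Likewise $\ell_2^+(h)$ determines $h_{0,1}-h_{0,0}$.
So these increments are the same for $h$ and $h'$. By (\ref{P}), for $i=1,2$ we have
$P_i(h')=\beta P_i(h)$, where $\beta^3=1$ and $\beta$ may depend on $i$.
By assertion 1,
\[
\ell_1^-(\sigma^{e_i}h')=\beta^2\,\ell_1^-(\sigma^{e_i}h)
\]
as points of the circle. Both lines lie in $U(-1)$, which forces $\beta=1$.
Therefore $\sigma^{e_i}h$ and $\sigma^{e_i}h'$ again have the same four lines.
By induction, $h$ and $h'$ have the same increments throughout $\Z_{\geq0}^2$.

4. Write $\asymp$ for equality up to factors bounded above and below by absolute
constants. The angle between $\ell_k^+$ and $\ell_k^-$ is bounded below, so for
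$v=e_i$ we have $\lambda^+\lambda^-\asymp|\det\iota_k\widetilde P_i(h)|=|t_k|$.
We now use (\ref{table}). For $k=1$ and $i=1,2$, the line $\ell_1^+(h)$ is bounded
away from the limiting kernel, so $\lambda^+\asymp t$ and $\lambda^-\asymp1$.
In the same way, for $k=2$ we have $\lambda^+\asymp1$, $\lambda^-\asymp t^{-1}$ if
$i=1$, and $\lambda^-\asymp1$, $\lambda^+\asymp t^{-1}$ if $i=2$. Thus
\[
\chi(e_1,h)=(\log t,\log t)+O(1),\qquad \chi(e_2,h)=(\log t,-\log t)+O(1).
\]
Since $\chi(u+v,h)=\chi(u,\sigma^vh)+\chi(v,h)$, assertion 4 follows.
\end{proof}

\subsubsection{Completion of the proof}

\begin{proof}[Proof of lemma \ref{hard}]
Fix $t$ so large that proposition \ref{lines} holds and that the error terms in its
last assertion have Euclidean length at most $\frac15\log t$.

On each of the six arcs $U(\xi)$ make a smooth choice of a unit vector in each line.
Let $\Phi_k(h)\in\SL_2(\R)$ be the matrix whose first column is the chosen unit
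vector of $\ell_k^+(h)$ and whose second column lies in $\ell_k^-(h)$. Put
\[
\Phi(h)=\diag(\Phi_1(h),\Phi_2(h))\in G .
\]
The matrix $\Phi(h)$ is a Lipschitz function of the four lines, and the lengths of
its columns are bounded above and below. So (a) follows from assertion 2 of
proposition \ref{lines}. If $\Phi(h')\in\Phi(h)\Ah$, then corresponding columns span
the same lines, and (c) follows from assertion 3.

It remains to prove (b). By assertion 1 and (\ref{inGamma}), for $v\in\Lambda$ we
have
\[
C(v,h)\Phi(h)=\Phi(\sigma^vh)\,\delta(v,h)\qquad\text{with}\quad\delta(v,h)\in\Ah .
\]
The element $\varepsilon\in\OO_B$ is the matrix
$E=\diag(\varepsilon,\varepsilon,-\varepsilon^{-1},-\varepsilon^{-1})$. It lies in
$\Gamma\cap\Ah$ and commutes with every $\Phi(h)$. Hence for $a\in\Ah$,
$v\in\Lambda$ and $n\in\Z$,
\begin{equation}
\label{move}
\Gamma\Phi(h)\,a=\Gamma\Phi(\sigma^vh)\,E^n\delta(v,h)\,a .
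\end{equation}
In particular the right side of (b) is contained in the left side, whatever $Q$ is.
For the other inclusion we must choose $v$ and $n$ so that $E^n\delta(v,h)a$ lies in
a fixed compact set.

We claim that for every $h\in\HH$ and $x\in\R^2$ there is $v\in\Lambda$ with
$|x-\chi(v,h)|\leq5\log t$. Suppose that $r=|x-\chi(v,h)|>5\log t$ for some $v$.
By assertion 4 and our choice of $t$, replacing $v$ by one of $v\pm f_1$, $v\pm f_2$
changes $\chi(v,h)$ by a vector of length $\rho\in[\frac95\log t,\frac{11}5\log t]$
which makes an angle of at most $\frac\pi4+\arcsin\frac1{10}<\frac\pi3$ with
$x-\chi(v,h)$. The square of the new distance to $x$ is at most
\[
r^2-r\rho+\rho^2\leq r^2-\rho^2 .
\]
So finitely many such steps prove the claim.

Now consider the homomorphism $\theta:\Ah\to\R^3$,
\[
\theta(\diag(a_1,a_2,a_3,a_4))
=\big(\log|a_1/a_2|,\ \log|a_3/a_4|,\ \log|a_1a_2|\big).
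\]
It is a proper map. The first two coordinates of $\theta(\delta(v,h))$ differ from
$\chi(v,h)$ by an amount bounded independently of $v$ and $h$, because the lengths of
the columns of $\Phi$ are bounded above and below. By the claim, given $h$ and $a$ we
can choose $v$ so that the first two coordinates of $\theta(\delta(v,h)a)$ are
bounded by a constant independent of $h$ and $a$. Since
$\theta(E)=(0,0,2\log\varepsilon)$, we can then choose $n$ so that the third
coordinate of $\theta(E^n\delta(v,h)a)$ lies in $[0,2\log\varepsilon]$.
By (\ref{move}), (b) holds with $Q$ the preimage under $\theta$ of a large closed
ball about the origin.
\end{proof}

\section{Application to invariant measures}

\noindent In \cite{ELMV} the acting group is the group $H$ of all diagonal matrices
in $\PGL_4(\R)$, and the lattice is the image $\overline\Gamma$ in $\PGL_4(\R)$ of
the unit group of an order of $D$. We treat this setting together with ours.

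\begin{cor}
\label{measures}
Let $D$ be suitable and let $\Gamma$ be a lattice associated with $D$. Then
$\Gamma\backslash G$ carries uncountably many ergodic $A$-invariant probability
measures, with pairwise disjoint supports, none of which is homogeneous.
Likewise $\overline\Gamma\backslash\PGL_4(\R)$ carries an ergodic $H$-invariant
probability measure which is not homogeneous. Thus Conjecture 1.2 of \cite{ELMV}
fails for lattices of type (L-2).
\end{cor}

\begin{proof}
As $A$ is abelian, each minimal set $M$ of theorem \ref{main} carries an ergodic
$A$-invariant probability measure $\mu$, whose support is necessarily $M$. Suppose
that $\mu$ is homogeneous. Its stabilizer $F$ in $G$ is a closed group containing
$A$, it preserves $M$, and one of its orbits $xF\subset M$ has full measure. Since
$\dim M=3$, the group $A$ is open in $F$. So $xF$ is a countable union of $A$-orbits,
and one of them has positive measure. The stabilizer of a point of this orbit is then
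a lattice in $A\cong\R^3$, so the orbit is compact. This contradicts the theorem.

For the second statement take $\Gamma=\OO^1$, where $\OO$ is the order defining
$\overline\Gamma$. The natural map
$\Gamma\backslash G\to\overline\Gamma\backslash\PGL_4(\R)$ is a finite covering of
its image, and $A$ maps onto a subgroup of finite index in $H$. The union of the
$H$-translates of the image of $M$ is therefore compact and $H$-invariant, has
dimension $3$, and contains no compact orbit. The argument above applies to any
ergodic $H$-invariant probability measure on it.
\end{proof}

\section{Rank one factors}

\noindent The conjectures of \cite{KS} and \cite{Mar} apply to arbitrary lattices.
Because of Rees' example they allow an exception: the orbit or the measure may lie in
a closed orbit of a larger group, which maps algebraically onto a space where $A$ acts
through a one-parameter group. In Rees' example this flow is the geodesic flow of a
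hyperbolic surface, and it is the source of the non-homogeneous sets.

Our sets lie in closed orbits of the group of block diagonal matrices with two blocks
of size two. The determinant of a block gives a factor on which $A$ acts by rotations
of a circle. So we make no claim against formulations, such as the one in the survey
\cite{L}, in which a circle rotation counts as an exception. A rotation flow has only
homogeneous minimal sets and ergodic measures, however, and no other one-parameter
factor exists.

\begin{pro}
Let $M$ be as in theorem \ref{main} and let $x\in M$. Let $F$ be a closed connected
subgroup of $G$ containing $A$ such that $xF$ is closed, and let $F_x$ be the
stabilizer of $x$ in $F$. Let $\phi$ be a continuous homomorphism of $F$ onto a Lie
group $F'$ such that $\phi(F_x)$ is closed and $\dim\phi(A)\leq1$. Then
$\dim F'\leq1$, so that $\phi(F_x)\backslash F'$ is a point or a circle.
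\end{pro}

\begin{proof}
The Lie algebra of $F$ is spanned by that of $A$ and by the elementary matrices
$E_{ij}$, where $(i,j)$ runs over the edges of a transitive directed graph on four
vertices. The orbit $xF$ is compact, so $F_x$ is a cocompact lattice and $F$ is
unimodular. Hence every vertex has as many incoming as outgoing edges. Every edge
then lies on a directed cycle, and by transitivity the graph is symmetric. So, after
a permutation of the coordinates, $F$ is the identity component of a group of block
diagonal matrices.

The Lie algebra of $F'$ is thus split reductive, of rank $\dim\phi(A)\leq 1$.
If $\dim F'>1$, it is the factor $\mathfrak{sl}(W)$ belonging to a block
$W\subset\R^4$ of dimension two. Suppose this is so, and let $N=\ker\phi$.
The elements of $N$ act trivially on $\mathfrak{sl}(W)$, so they act on $W$ by
scalars. The group $\phi(F_x)$ is closed and countable, hence discrete, and so
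$F_x\cap N$ is cocompact in $N$ \cite[Theorem 1.13]{Ra}.

Write $x=\Gamma g$, fix an order $\OO$, and let
$\Delta=g(F_x\cap N)g^{-1}\cap\OO^1$, which has finite index in
$g(F_x\cap N)g^{-1}$. The $\Q$-span $Z$ of $\Delta$ is a division subalgebra of $D$
acting on $gW$ by real scalars, so it is a field. Each embedding of $Z$ occurs in
$\C^4$ with multiplicity $4/[Z:\Q]$, and therefore $[Z:\Q]\leq2$. As $\Delta$ consists
of units of $Z$, it is virtually cyclic. Thus $N$ has a cocompact virtually cyclic
subgroup, and so has at most linear growth. This is impossible, because $N\cap A$
contains a closed copy of $\R^2$.
\end{proof}

\section{Limits of compact orbits}

\noindent Each compact $A$-orbit carries a unique invariant probability measure.
Solan and Yifrach \cite[\S1.4]{SY} ask which measures arise as limits of these on
quotients defined by division algebras. Since such a limit is $A$-invariant, the
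conjecture of \cite{ELMV} would have implied a positive answer to the following.

\begin{question}
Let $\mu$ be a weak-$*$ limit of the invariant probability measures on a sequence of
compact $A$-orbits in $\Gamma\backslash G$. Are the ergodic components of $\mu$
homogeneous?
\end{question}

\noindent They need not be. Let $\Gamma$ and $\Phi$ be as in lemma \ref{hard}, and
fix a sequence of signs $\boldsymbol\gamma$.

\begin{pro}
Let $h_n=S_{\gamma_1}\cdots S_{\gamma_n}0$. The orbits $\pi(\Phi(h_n))A$ are compact,
and every weak-$*$ limit point $\mu$ of their invariant probability measures is
supported on $Y_{\boldsymbol\gamma}$. No $A$-invariant probability measure on
$Y_{\boldsymbol\gamma}$ is homogeneous, so $\mu$ has no homogeneous ergodic
component.
\end{pro}

\begin{proof}
The function $h_n$ is invariant under $3^n\Z^2$. So the union in part (b) of lemma
\ref{hard} is finite, and the orbit $\pi(\Phi(h_n))\Ah$ is compact. As $A$ has finite
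index in $\Ah$, the orbit $\pi(\Phi(h_n))A$ is compact too.

This orbit lies in $Y(\Omega_{\boldsymbol\gamma,n})$. These compact sets decrease
with $n$, and by (\ref{Y}) and the compactness of $\HH\times Q$ their intersection is
$Y_{\boldsymbol\gamma}$. Hence $\mu(Y_{\boldsymbol\gamma})=1$. We have shown that
$Y_{\boldsymbol\gamma}$ has dimension $3$ and contains no compact orbit, so the proof
of corollary \ref{measures} applies to the support of any invariant probability
measure on it.
\end{proof}

\end{document}
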